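\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\dbar}{\overline\partial}
\newcommand{\cC}{\mathcal C}
\newcommand{\tC}{\widetilde{\mathcal C}}
\newcommand{\cE}{\mathcal E}
\newcommand{\bE}{\overline{\mathcal E}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
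\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{que}[thm]{Question}
\newtheorem{con}[thm]{Conjecture}
\numberwithin{equation}{section}

\begin{document}

\title[Holonomy of pseudoconcave CR manifolds]{Holonomy of pseudoconcave CR manifolds and failure of the Kodaira embedding theorem on open sets of CR structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32V30, 32G07, 32F10, 32W10}

\begin{abstract}
Let $X$ be a compact real hypersurface of $\PP^n$ whose Levi form is non-degenerate, with at least two eigenvalues of each sign. We describe all CR structures on $X$ close to the given one. Each comes from a developing map with holonomy in $\SL(n+1,\C)$, every small holonomy occurs, and the CR meromorphic functions are the rational invariants of a linear group determined by the holonomy. Consequently, in every Levi signature $(p,q)$ with $p,q\geq2$, there is a non-empty open set of CR structures which have positive anticanonical bundle and no non-constant CR meromorphic function. Thus the Kodaira embedding theorem fails for these CR manifolds even if the structure may be perturbed.
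\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

By Boutet de Monvel~\cite{BdM}, a compact strongly pseudoconvex CR manifold of dimension at least five is embedded by its CR functions. If the Levi form has eigenvalues of both signs, one has to look instead for an embedding into projective space, by sections of a line bundle. The basic problem is whether positive curvature produces such sections, as it does in Kodaira's theorem. Hsiao~\cite[Conjecture 1.1]{Hs15}, following Marinescu~\cite{Ma96}, formulated the expected answer.

\begin{con}\label{con}
Let $X$ be a compact CR manifold of dimension $2n-1$ whose Levi form has at least two eigenvalues of each sign. Then every positive CR line bundle $L$ over $X$ is big, that is, $\dim H^0_b(X,L^k)$ has order $k^n$.
\end{con}

The Morse inequalities of Hsiao and Marinescu~\cite{HM12} give this when the curvature is suitably related to the Levi form. The main theorem of~\cite{Hs15} needs no such relation, but requires a transversal CR flow compatible with the bundle and its metric. Embedding theorems have since been proved in the presence of a transversal action~\cite{HLM21,HHL22}, and under a spectral gap hypothesis~\cite{Hs18}.

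There is good reason to doubt the statement in general. Falla Luza, Loray and Pereira~\cite{FLP} showed that a neighborhood of a projective manifold with ample normal bundle may carry no non-constant meromorphic function. Their examples are leaf spaces of foliations without rational first integrals. Examples of this kind leave open the possibility that positivity always gives an embedding after a small change of the structure. A generic complex torus is not projective, but it is a limit of projective tori. For strongly pseudoconvex boundaries, algebraic approximation is always possible by Lempert~\cite{Le95}. For compact K\"ahler manifolds the corresponding question is Kodaira's problem, which Voisin~\cite{Vo04} answered negatively. We study the CR version.

\begin{que}\label{que}
Let $X$ and $L$ satisfy the hypotheses of Conjecture~\ref{con}. Is the CR structure of $X$ a limit of CR structures which embed into projective space, or at least of structures which carry a big line bundle?
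\end{que}

The answer is negative in every signature.

\begin{thm}\label{t-open}
Let $p,q\geq2$. There exist a compact connected manifold $X$ of dimension $2(p+q)+1$ and a non-empty set $\cU$, open in the $C^\infty$ topology in the space of all CR structures on $X$, such that for every $J\in\cU$:
\begin{enumerate}
\item[(i)] $(X,J)$ is locally embeddable, with non-degenerate Levi form of signature $(p,q)$;
\item[(ii)] the anticanonical bundle $K_J^{-1}$ is positive, and $H^0_b(X,K_J^{-k})=0$ for all $k\geq1$;
\item[(iii)] every CR meromorphic function on $(X,J)$ is constant.
\end{enumerate}
The closure of $\cU$ contains the CR structure of a real hypersurface of $\PP^{p+q+1}$.
\end{thm}

By (iii), every CR map from $(X,J)$ to a projective space is constant, and no locally trivial CR line bundle has two independent sections.

The point of Theorem~\ref{t-open} is that $\cU$ is open. To prove this one must control \emph{all} abstract CR structures near a given one. We do so near every hypersurface of $\PP^n$ of signature $(p,q)$, $p,q\geq 2$, in Theorem~\ref{main} below. Earlier work on perturbations of projective pseudoconcave manifolds, by Marinescu~\cite{Ma04}, Laurent-Thi\'ebaut~\cite{LT} and Brinkschulte, Hill and Nacinovich~\cite{BHN}, gives conditions on the manifold or on the perturbation under which sections or embeddings persist. Theorem~\ref{main} has no such condition, and it also describes the structures for which the embedding is lost.

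\subsection{Some standard notations}

All CR structures are smooth, integrable and of hypersurface type. A CR structure $J$ on a manifold $X$ of dimension $2n-1$ is given by its bundle $T^{0,1}_J\subset\C TX$, and the set of all $J$ has the $C^\infty$ topology. A CR vector bundle $E$ is a smooth bundle with a flat partial connection along $T^{0,1}_J$. We write $H^j_b(X,E)$ for the cohomology of its $\dbar_b$-complex $\Omega^{0,\bullet}(X,E)$ of smooth forms.

The canonical bundle is $K_J=\Lambda^n(T^{0,1}_J)^\perp$, with partial connection $\sigma\mapsto\iota_Zd\sigma$. It has local CR frames if $J$ is locally embeddable. A CR meromorphic function is a section of the sheaf of total quotient rings of the sheaf of smooth CR functions. We denote the ring of these by $\mathcal M(X,J)$.

A CR line bundle is \emph{positive} if it has a Hermitian metric and a metric connection, extending the partial connection, whose curvature is positive definite on $T^{1,0}_J$. In a local CR frame with weight $\phi$, this Hermitian form equals the form $M^\phi$ of~\cite{HM12,Hs15} plus a real multiple of the Levi form. If $J$ is locally embeddable, a change of frame removes the multiple at any given point.

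\subsection{Developing maps}

Until Section~\ref{s-ex}, we fix a compact connected smooth real hypersurface $X\subset\PP^n$ with non-degenerate Levi form of signature $(p,q)$, $p,q\geq2$. Its CR structure is denoted by $J_0$. Put
\[
V=\C^{n+1},\qquad \cC=\{z\in V\setminus0;\ [z]\in X\},\qquad \Gamma=\pi_1(\cC).
\]
The group $\Gamma$ acts on the universal cover $\tC$. The action $z\mapsto e^tz$ of $\C$ lifts to an action $x\mapsto t\cdot x$ on $\tC$ which commutes with $\Gamma$. The map $x\mapsto(2\pi i)\cdot x$ is a central element $c\in\Gamma$. The Euler field $\cE=\sum z_a\partial/\partial z_a$ and its conjugate are complex vector fields on $\cC$. We also write $z$ for the natural map $\tC\to V$, and $dz=dz_0\wedge\dots\wedge dz_n$.

\begin{defn}
A \emph{developing map} is a smooth immersion $\Psi:\tC\to V$ such that
\begin{equation}\label{e-dev}
\Psi(\gamma x)=\rho(\gamma)\Psi(x),\qquad \Psi(t\cdot x)=e^{tB}\Psi(x),\qquad \gamma\in\Gamma,\ t\in\C,
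\end{equation}
for a representation $\rho:\Gamma\to\GL(V)$, its \emph{holonomy}, and a matrix $B$ with $\norm{B-I}<1/10$. It is \emph{unimodular} if $\det\rho=1$ and $\tr B=n+1$.
\end{defn}

The image of $\Psi$ spans $V$. Hence $B$ commutes with $\rho$, and $\rho$ determines $B$:
\begin{equation}\label{e-B}
B=I+\frac1{2\pi i}\log\rho(c),
\end{equation}
with the principal logarithm. Let $G(\rho)\subset\GL(V)$ be the group generated by $\rho(\Gamma)$ and the matrices $e^{tB}$, $t\in\C$.

The immersed hypersurface $\Psi(\tC)$ is a union of complex orbits of the vector field $Bz$. Thus $\Psi$ realizes $X$ locally as a real hypersurface in the local orbit space of this field. By \eqref{e-dev}, these realizations define a locally embeddable CR structure on $X$, which we say is \emph{induced} by $\Psi$. The map $\Psi=z$ induces $J_0$.

\subsection{The structure theorem}

We give $\Hom(\Gamma,\SL(V))$ the topology of convergence on a finite set of generators.

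\begin{thm}\label{main}
There exist an open neighborhood $\cN$ of $J_0$ in the space of all CR structures on $X$ and a continuous map
\[
\cN\to\Hom(\Gamma,\SL(V)),\qquad J\mapsto\rho_J,
\]
with $\rho_{J_0}$ trivial, such that the following hold.
\begin{enumerate}
\item[(a)] Every $J\in\cN$ is induced by a unimodular developing map with holonomy $\rho_J$. Its Levi form has signature $(p,q)$, and $K_J^{-1}$ is positive.
\item[(b)] $\mathcal M(X,J)$ is isomorphic to the field of $G(\rho_J)$-invariant rational functions on $V$.
\item[(c)] Every $\rho\in\Hom(\Gamma,\SL(V))$ close enough to the trivial representation is conjugate to $\rho_J$ for some $J=J(\rho)\in\cN$. Moreover, $J(\rho)\to J_0$ as $\rho$ tends to the trivial representation.
\end{enumerate}
\end{thm}

The developing map is essentially unique (Proposition~\ref{p-unique}). So a small deformation of $J_0$ consists of a choice of holonomy and a displacement of the hypersurface.

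\begin{cor}\label{cor}
With the notations of Theorem~\ref{main}:
\begin{enumerate}
\item[(i)] $\mathcal M(X,J)$ has transcendence degree $n$ if and only if $\rho_J(\Gamma)$ is finite.
\item[(ii)] If $H^1(\cC,\C)\neq0$, then $J_0$ lies in the closure of an open set of CR structures which admit no CR immersion into any projective space.
\item[(iii)] If $\Gamma$ maps onto a free group of rank two, then $J_0$ lies in the closure of an open set of CR structures $J$ for which $\rho_J(\Gamma)$ is Zariski dense in $\SL(V)$ and $\mathcal M(X,J)=\C$.
\end{enumerate}
\end{cor}

\begin{rem}
These results are local in the space of CR structures. Unlike Voisin's manifolds, the examples of Theorem~\ref{t-open} have no topological obstruction to projectivity. We also do not obtain an intrinsic characterization of all projective pseudoconcave CR manifolds.
\end{rem}

\subsection{The outline of the proof of Theorem~\ref{main}}

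Given $J$ near $J_0$, we try to deform the homogeneous coordinates $z$ into CR sections. The obstruction lies in $H^1_b(X,V\otimes\mathcal O(1))$. In Section~\ref{s-coh} we show that this group is generated by closed matrix-valued one-forms on $\cC$. The obstruction can therefore be removed by coupling the equation to a connection on $\cC\times V$. In Section~\ref{s-exist} we do this, and prove that the integrability of $J$ forces the connection to be flat. A parallel frame then gives the developing map.

In Section~\ref{s-cont} we prove that equivariant CR functions on $\tC$ continue analytically to all of $V$. This gives (b), and shows that the holonomy is an invariant of $J$. Section~\ref{s-proof} completes the proof. Section~\ref{s-ex} contains examples and the proof of Theorem~\ref{t-open}.

Several ideas are borrowed. Non-algebraic concave manifolds are built from leaf spaces in~\cite{FLP}, and linear flows appear in the deformation theory of the Hopf fibration~\cite{Ha85}. Section~\ref{s-coh} is a CR counterpart of the comparison between formal and de Rham cohomology in projective space~\cite{Og73}. We use Kuranishi's gauge~\cite{Ku65} and the Ehresmann--Thurston construction~\cite{Go88}. The use of pseudoconvexity to continue maps into projective space goes back at least to Ivashkovich~\cite{Iv83}.

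\section{Kohn--Rossi cohomology in low degrees}\label{s-coh}

We recall the estimates of Folland and Stein~\cite[\S16]{FS74}, see also~\cite{BG88}. Coefficients in a bundle add only terms of lower order. Let $H\subset TX$ be the contact distribution of $J_0$. Let $S^k$ be the Hilbert space of sections having $k$ derivatives along $H$ in $L^2$, with norm $\norm{\cdot}_k$. The space $S^{2k}$ embeds continuously in the usual Sobolev space $W^k$.

\begin{thm}\label{t-FS}
Consider a CR structure on $X$ with contact distribution $H$ and signature $(p,q)$, a Levi metric, and a Hermitian CR vector bundle $E$. Let $j\neq p,q$, for instance $j=0,1$. For each $k\geq 0$, the kernel $\cH^j$ of the Kohn Laplacian $\Box_b:S^{k+2}\to S^k$ on $E$-valued $(0,j)$-forms is finite dimensional and consists of smooth forms. The operator $\Box_b$ is an isomorphism between the $L^2$-orthogonal complements of $\cH^j$ in these spaces, and $\cH^j\cong H^j_b(X,E)$.
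\end{thm}

In the rest of this section we work with $J_0$. Let $L=\mathcal O(1)|_X$. Sections of $L^k$ are functions on $\cC$ with $f(\lambda z)=\lambda^kf(z)$, $\lambda\in\C^*$.

Let $\cA_k^\bullet$ be the space of smooth complex forms $u$ on $\cC$ such that $\lambda^*u=\lambda^ku$ for $\lambda\in\C^*$ and $\iota_{\bE}u=0$. By Cartan's formula it is a complex under $d$. The forms $dz_0,\dots,dz_n$ are a frame of the annihilator of $T^{0,1}\cC$. Filter $\cA_k^\bullet$ by the powers $F^l$ of the ideal which they generate. Then
\begin{equation}\label{e-gr}
F^l/F^{l+1}\cong\Lambda^lV^*\otimes\Omega^{0,\bullet-l}(X,L^{k-l}),
\end{equation}
and $d$ induces $\pm\dbar_b$ on the right side. For $l=0$, the quotient map is the restriction $r:\cA_k^\bullet\to\Omega^{0,\bullet}(X,L^k)$ to $T^{0,1}\cC$.

The connecting homomorphism of $0\to F^1/F^2\to F^0/F^2\to F^0/F^1\to0$ has components
\[
\partial_a:H^j_b(X,L^k)\to H^j_b(X,L^{k-1}),\qquad a=0,\dots,n.
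\]
Explicitly, if $u\in\cA^j_k$ and $\dbar_b(ru)=0$, then $du=\sum dz_a\wedge v_a$ with $v_a\in\cA^j_{k-1}$, and $\partial_a[ru]=[rv_a]$. On $H^j_b(X,L^k)$ we have
\begin{equation}\label{e-weyl}
\partial_az_b=z_b\partial_a+\delta_{ab},\qquad \sum_az_a\partial_a=k.
\end{equation}
The first identity is the Leibniz rule. For the second, apply $r$ to $ku=\iota_\cE du+d\iota_\cE u$, which gives $k\,ru=\sum z_a\,rv_a+\dbar_b(r\iota_\cE u)$.

\begin{lem}\label{l-van}
For $j=0,1$ we have $H^j_b(X,L^{-1})=H^j_b(X,L^{-2})=0$.
\end{lem}

\begin{proof}
By Theorem~\ref{t-FS}, $h_k=\dim H^j_b(X,L^k)$ is finite. By \eqref{e-weyl}, the operator $\sum z_a\partial_a$ equals $k$ on $H^j_b(X,L^k)$, and $\sum\partial_az_a$ equals $n+k$ on $H^j_b(X,L^{k-1})$. These two operators have the same trace, so
\[
kh_k=(n+k)h_{k-1}.
\]
Take $k=0$ and then $k=-1$, and recall that $n\geq5$.
\end{proof}

Put $\cA^\bullet=\cA_0^\bullet$ and $E=V\otimes L$. The inclusion $z:\cC\to V$ is a CR section of $E$. We obtain a morphism of complexes
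\[
R:\cA^\bullet\otimes\End V\to\Omega^{0,\bullet}(X,E),\qquad R\beta=(r\beta)z.
\]

\begin{prop}\label{p-coh}
The map induced by $R$ in cohomology is surjective in degree one and injective in degree two.
\end{prop}

\begin{proof}
By \eqref{e-gr}, the only groups which can contribute to $H^2(F^1\cA^\bullet)$ are $V^*\otimes H^1_b(X,L^{-1})$ and $\Lambda^2V^*\otimes H^0_b(X,L^{-2})$. Both vanish by Lemma~\ref{l-van}. Hence $r:H^j(\cA^\bullet)\to H^j_b(X)$ is surjective for $j=1$ and injective for $j=2$.

We may treat each row of $\beta$ separately. On a row, $R$ is the map $(\beta_a)\mapsto\sum z_a\,r\beta_a$.

If $\xi\in H^1_b(X,L)$, then $\xi=\sum z_a\partial_a\xi$ by \eqref{e-weyl}, and each $\partial_a\xi\in H^1_b(X)$ is in the image of $r$. This proves surjectivity.

Now let $\beta_a\in\cA^2$ be closed, with $\sum z_a[r\beta_a]=0$. Since $d\beta_a=0$, we have $\partial_b[r\beta_a]=0$. Applying $\partial_b$ and using \eqref{e-weyl}, we get $[r\beta_b]=0$ for every $b$. So each $\beta_b$ is exact in $\cA^\bullet$.
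\end{proof}

\section{Analytic continuation along a developing map}\label{s-cont}

Fix a compact set $K\subset\tC$ which meets every orbit of $\Gamma\times\R\subset\Gamma\times\C$. Fix $\chi\in C^\infty_0(\tC)$ with $0\leq\chi\leq1$ and $\chi=1$ on $K$, and a compact neighborhood $K'$ of $\operatorname{supp}\chi$.

We call a developing map \emph{$\varepsilon$-small} if the numbers $\norm{B-I}$, $\norm{\Psi-z}_{C^3(K')}$ and $\norm{\rho(\gamma)-I}$, for $\gamma$ in a fixed finite generating set of $\Gamma$, are less than $\varepsilon$. For $\varepsilon$ small, such a map does not vanish, and the induced structure on $X$ has signature $(p,q)$. We give $\tC$ the CR structure pulled back by $\Psi$. Its Levi form is the pull-back of the Levi form of the induced structure, and $\cE$ spans its kernel.

We use two classical facts.
\begin{itemize}
\item On a real hypersurface whose Levi form has eigenvalues of both signs, each germ of smooth CR function is the restriction of a unique germ of holomorphic function (Lewy, see~\cite[Chapter 14]{Bo91}).
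\item Let $\mathcal R\to V$ be a connected component of the space of germs of meromorphic functions on $V$, or of holomorphic maps from $V$ to a finite dimensional vector space. Then $\mathcal R$ is a pseudoconvex Riemann domain (Hartogs, E.~E.~Levi, Oka, see~\cite{JP00}). Hence either $\mathcal R\to V$ is an isomorphism, or the Euclidean boundary distance $\delta$ of $\mathcal R$ is finite and $-\log\delta$ is continuous and plurisubharmonic.
\end{itemize}

\begin{thm}\label{t-cont}
There is $\varepsilon_0>0$ such that the following holds for every $\varepsilon_0$-small developing map $\Psi$. Let $f$ be either a CR map from $\tC$ to a finite dimensional vector space, equivariant for a linear representation of $\Gamma\times\C$, or a $(\Gamma\times\C)$-invariant CR meromorphic function on $\tC$. Then $f=F\circ\Psi$, where $F$ is holomorphic and equivariant, respectively meromorphic and invariant, on all of $V$.
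\end{thm}

\begin{proof}
For each $x\in\tC$ there is a unique germ $F_x$ at $\Psi(x)$ such that $f=F_x\circ\Psi$ near $x$. The map $x\mapsto F_x$ is continuous, so it takes values in one component $\mathcal R$ of the space of germs. The group $\Gamma\times\C$ acts on the space of germs, covering its action on $V$ by $\rho(\gamma)e^{tB}$. By uniqueness, $x\mapsto F_x$ is equivariant. Hence $\mathcal R$ is invariant.

It suffices to show that $\mathcal R\to V$ is an isomorphism. Suppose that it is not, and put
\[
u(x)=\log\abs{\Psi(x)}-\log\delta(F_x),\qquad x\in\tC .
\]

\emph{Step 1: there is $\kappa>0$, independent of $\Psi$ and $f$, such that $u+\kappa\chi$ has no local maximum in $\{\chi>0\}$.}

Suppose that $x_0$ is such a maximum. Let $\Sigma$ be the image under $\Psi$ of a small neighborhood of $x_0$, and let $z^0=\Psi(x_0)$. We regard $\delta$ as a function near $z^0$ in $V$. Since $\Psi$ is $C^3$-close to $z$ on $K'$, the function $\chi\circ\Psi^{-1}$ extends from $\Sigma$ to a smooth function $\tilde\chi$ near $z^0$ whose complex Hessian is bounded by a uniform constant $C$.

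At each $w\in\Sigma$ there is a unit vector $Z\in T^{1,0}_w\Sigma$ which is null for the Levi form and orthogonal to $w$. Indeed, there is a null vector outside the Levi kernel $\C Bw$, and we may add a multiple of $Bw$ to it, where $\langle Bw,w\rangle\neq0$. For this vector,
\[
\partial\dbar\log\abs z\,(Z,\overline Z)=\frac1{2\abs w^2}\geq c_0,
\]
with $c_0>0$ uniform. Take $\kappa=c_0/(2C)$.

Let $v_\nu$ be smooth plurisubharmonic functions converging uniformly to $-\log\delta$ near $z^0$, and put
\[
U_\nu=v_\nu+\log\abs z+\kappa\tilde\chi-\abs{z-z^0}^4 .
\]
The limit of $U_\nu|_\Sigma$ has a strict local maximum at $z^0$. So $U_\nu|_\Sigma$ has a local maximum at a point $w_\nu$, with $w_\nu\to z^0$. Let $\varrho$ be a defining function of $\Sigma$. At $w_\nu$ we have $dU_\nu=\mu\,d\varrho$ for some $\mu\in\R$, and the real Hessian of $U_\nu-\mu\varrho$ is non-positive on $T\Sigma$. Hence $\partial\dbar U_\nu(Z,\overline Z)\leq0$ for every Levi-null $Z\in T^{1,0}_{w_\nu}\Sigma$. For the vector chosen above, however, $\partial\dbar U_\nu(Z,\overline Z)\geq c_0/2-o(1)$. This contradiction proves Step 1.

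\emph{Step 2: $u$ is almost invariant.}

There is a fixed compact set $S\subset\Gamma\times\R$ such that $\operatorname{supp}\chi\subset S\cdot K$. Let $g=(\gamma,t)\in S$ and $M=\rho(\gamma)e^{tB}$. The action of $g$ multiplies each of $\abs\Psi$ and $\delta$ by a factor between $\norm{M^{-1}}^{-1}$ and $\norm M$. Therefore
\[
\abs{u(gx)-u(x)}\leq\log\big(\norm M\norm{M^{-1}}\big).
\]
As $\varepsilon_0\to0$, we have $e^{-t}M\to I$ uniformly on $S$. Choose $\varepsilon_0$ so that the right side is at most $\kappa/2$. Then $u\leq\max_Ku+\kappa/2$ on $\operatorname{supp}\chi$.

The maximum of $u+\kappa\chi$ on $\operatorname{supp}\chi$ is at least $\max_Ku+\kappa$. It is therefore attained at a point where $\chi>0$. This contradicts Step 1.
\end{proof}

\begin{prop}\label{p-field}
If $J$ is induced by an $\varepsilon_0$-small developing map with holonomy $\rho$, then $\mathcal M(X,J)$ is isomorphic to the field of $G(\rho)$-invariant rational functions on $V$.
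\end{prop}

\begin{proof}
An invariant meromorphic function on $V$ descends to the local orbit spaces of $Bz$, and so defines an element of $\mathcal M(X,J)$. By Theorem~\ref{t-cont}, every element arises in this way, from a unique function $F$. It remains to prove that $F$ is rational.

Assume $F\neq0$, and write its germ at the origin as $P/Q$ with $P,Q$ coprime. Let $\mathcal D=\sum(Bz)_a\partial/\partial z_a$. From $\mathcal DF=0$ we get $\mathcal DP=hP$ and $\mathcal DQ=hQ$ for one holomorphic germ $h$. Since $\norm{e^{tB}}\leq e^{9t/10}$ for $t\leq0$, the integral
\[
v(z)=\int_{-\infty}^0\big(h(e^{tB}z)-h(0)\big)\,dt
\]
defines a holomorphic germ, and $\mathcal Dv=h-h(0)$. Thus $e^{-v}P$ and $e^{-v}Q$ are eigenfunctions of $\mathcal D$ with eigenvalue $h(0)$.

The operator $\mathcal D$ preserves the homogeneous polynomials of degree $k$, and its eigenvalues on them have real part at least $9k/10$. Hence $e^{-v}P$ and $e^{-v}Q$ are polynomials.
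\end{proof}

\begin{prop}\label{p-unique}
After decreasing $\varepsilon_0$, the following holds. If two $\varepsilon_0$-small unimodular developing maps $\Psi,\Psi'$ induce the same CR structure $J$, then
\[
\Psi'(x)=M\Psi(h(x)\cdot x)
\]
for some $M\in\SL(V)$ and some smooth function $h$ pulled back from $X$. In particular, their holonomies satisfy $\rho'=M\rho M^{-1}$.
\end{prop}

\begin{proof}
The form $\Omega=\Psi^*(\iota_{Bz}dz)$ is $\Gamma$-invariant, has weight $n+1$ under the action of $\C$, and is annihilated by $\iota_\cE$ and $\iota_{\bE}$. It is a nowhere vanishing section of $K_J\otimes L^{n+1}$, and $d\Omega=(n+1)\Psi^*dz$. Define $\Omega'$ in the same way.

Both forms are close to $\iota_\cE dz$. Hence $\Omega'=e^{(n+1)h}\Omega$ for some $h\in C^\infty(X)$. The diffeomorphism $\Theta(x)=h(x)\cdot x$ of $\tC$ commutes with $\Gamma\times\C$, and $\Theta^*\Omega=\Omega'$. So the map $f=\Psi'\circ\Theta^{-1}$ satisfies $f^*dz=\Psi^*dz$.

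The kernel of this form is the bundle $T^{0,1}\tC$ defined by $\Psi$, and also the one defined by $f$. Thus $f$ is a CR map. By Theorem~\ref{t-cont}, $f=F\circ\Psi$, where $F:V\to V$ is entire, has Jacobian one, and satisfies
\[
F(\rho(\gamma)e^{tB}z)=\rho'(\gamma)e^{tB'}F(z).
\]
The term of degree $k$ in the Taylor series of $F$ intertwines the action of $B$ on $\operatorname{Sym}^kV$ with $B'$. Their spectra lie within $k/10$ of $k$ and within $1/10$ of $1$, respectively. They are disjoint for $k\neq1$. Hence $F$ is linear.
\end{proof}

\section{The construction of developing maps}\label{s-exist}

The aim of this section is the following.

\begin{thm}\label{t-exist}
Every CR structure $J$ close enough to $J_0$ is induced by an $\varepsilon_0$-small unimodular developing map $\Psi_J$. Its holonomy depends continuously on $J$ and is trivial for $J=J_0$.
\end{thm}

Below, $o(1)$ denotes a quantity tending to zero as $J\to J_0$, and $C$ denotes constants independent of $J$. The operators $\dbar_b$, $\dbar_b^{\,*}$, $\Box_b$ and the spaces $\cH^j$ are those of $J_0$, with coefficients in $E=V\otimes L$. Let $\Pi$ be the orthogonal projection onto $\cH^1$.

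\subsection{Reduction to a fixed contact structure}

By Gray's theorem~\cite{Gr59}, proved by Moser's method, there is an isotopy of $X$ which carries $H$ to the contact distribution of $J$. It depends continuously on $J$ in the $C^\infty$ topology and is trivial for $J=J_0$. A fixed connection on $\cC\to X$ lifts it to an isotopy of $\tC$ commuting with $\Gamma\times\C$. Composition with the resulting diffeomorphism does not change the holonomy of a developing map.

We may therefore assume that $J$ has contact distribution $H$, provided we show that $\Psi_J\to z$ in $C^3$ on compact sets. Then
\[
T^{0,1}_J=\{Z+\varphi Z;\ Z\in T^{0,1}_{J_0}\},
\]
where $\varphi:T^{0,1}_{J_0}\to T^{1,0}_{J_0}$ tends to zero in $C^\infty$. We use $I+\varphi$ to identify the $(0,j)$-forms of $J$ with those of $J_0$.

\subsection{The line bundle}

The form $\iota_\cE dz$ is a nowhere vanishing CR section of $K_{J_0}\otimes L^{n+1}$. Let $\Omega_J$ be its orthogonal projection to $K_J\otimes L^{n+1}$. It vanishes nowhere for $J$ near $J_0$. There is a unique partial connection on the smooth bundle $L$, along $T^{0,1}_J$, for which $\Omega_J$ is parallel. It is flat because the partial connection of $K_J$ is flat.

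Let $\dbar_J$ be the resulting differential on $\Omega^{0,\bullet}(X,E)$. The difference $\dbar_J-\dbar_b$ is a first order operator which differentiates only along $H$, and its coefficients tend to zero in $C^\infty$. Hence, for every $k$,
\begin{equation}\label{e-small}
\norm{\dbar_J-\dbar_b}_{S^{k+1}\to S^k}=o(1).
\end{equation}

The partial connection lifts each section $Z$ of $T^{0,1}_J$ to a $\C^*$-invariant vector field $\hat Z$ on $\cC$, unique modulo $\bE$, such that the covariant derivative of a section $f$ of $L$ is $\hat Zf$. These lifts and $\bE$ span an involutive bundle $\hat T_J$ of rank $n$. Restriction to $\hat T_J$ is a morphism of differential graded algebras
\[
r_J:(\cA^\bullet,d)\to(\Omega^{0,\bullet}(X),\dbar_J).
\]
It is given by a bundle map which tends to $r$ in $C^\infty$.

Regard $\Omega_J$ as an $n$-form on $\cC$. The fact that it is parallel means that $d\Omega_J$ is annihilated by $\hat T_J$. Also $\iota_\cE d\Omega_J=(n+1)\Omega_J\neq0$. Thus
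\begin{equation}\label{e-frame}
d\Omega_J\ \text{ is a closed frame of }\ \Lambda^{n+1}\hat T_J^\perp .
\end{equation}

\subsection{A family of connections}

Let $\theta$ be the restriction of $\partial\log\abs z^2$ to $\cC$. Then $\cA^j=\Omega^j(X)\oplus\theta\wedge\Omega^{j-1}(X)$, and $d\theta$ is a form on $X$. So $\cA^\bullet\otimes\End V$ is an elliptic complex on $X$. Choose metrics. Let $d^*$, $\mathbf G$ and $\mathbf H^j$ be its adjoint differential, Green operator and spaces of harmonic forms.

Fix $k\geq1$ such that $S^{k+2}\subset C^3$, and then $m$ such that $W^m\subset C^{k+3}$. For small $\tau\in\mathbf H^1$, the equation
\[
A=\tau-d^*\mathbf G(A\wedge A)
\]
has a unique small solution $A=A(\tau)\in W^m$. It depends holomorphically on $\tau$, and $A(\tau)=\tau+O(\abs\tau^2)$. Since $d^*\mathbf G$ gains a derivative, $A$ is smooth.

Let $F=dA+A\wedge A$ be its curvature, and let $F_h\in\mathbf H^2$ be the harmonic part of $F$. The Hodge decomposition of $A\wedge A$ gives $F=F_h+d^*d\mathbf G(A\wedge A)$, so $d^*F=0$. The Bianchi identity reads $dF=F\wedge A-A\wedge F$. The elliptic estimate yields
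\[
\norm{F-F_h}_{W^m}\leq C\norm{dF}_{W^{m-1}}\leq C\abs\tau\norm F_{W^m}.
\]
Hence, for small $\tau$,
\begin{equation}\label{e-F}
\norm{F-F_h}_{W^m}\leq C\abs\tau\abs{F_h},
\end{equation}
where $\abs\cdot$ denotes a norm on the finite dimensional spaces $\mathbf H^j$.

Put $D_{J,\tau}=\dbar_J+r_J(A(\tau))\wedge$ on $\Omega^{0,\bullet}(X,E)$. For every section $s$ of $E$,
\begin{equation}\label{e-D2}
D_{J,\tau}^2s=r_J(F)\,s .
\end{equation}
We do not know at this stage that $F=0$.

\subsection{The gauge-fixed equation}

By Proposition~\ref{p-coh}, there is a subspace $\mathbf T\subset\mathbf H^1$ such that $\Pi R:\mathbf T\to\cH^1$ is an isomorphism. For a section $u\in S^{k+2}\cap(\cH^0)^\perp$ and a small $\tau\in\mathbf T$, put
\[
\mathcal F_J(u,\tau)=\Big(\dbar_b^{\,*}D_{J,\tau}(z+u),\ \Pi D_{J,\tau}(z+u)\Big)\in\big(S^k\cap(\cH^0)^\perp\big)\times\cH^1 .
\]
This map is holomorphic in $(u,\tau)$. It depends continuously on $J$, and so does its differential. We have $\mathcal F_{J_0}(0,0)=0$, and the differential of $\mathcal F_{J_0}$ at $(0,0)$ is
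\[
(u,\tau)\mapsto\big(\Box_bu+\dbar_b^{\,*}R\tau,\ \Pi R\tau\big).
\]
It is invertible by Theorem~\ref{t-FS}. The implicit function theorem gives a solution $(u_J,\tau_J)$ of $\mathcal F_J=0$, continuous in $J$ and equal to zero at $J_0$.

From now on $A$, $F$ and $D=D_{J,\tau_J}$ refer to this solution. Put $s=z+u_J$ and $f=Ds$. Then $f$ belongs to the space
\[
N=\{g\in S^2;\ \dbar_b^{\,*}g=0,\ \Pi g=0\}
\]
of $E$-valued $(0,1)$-forms.

\begin{lem}\label{l-est}
For $g\in N$ and $\beta\in\mathbf H^2$,
\[
\norm g_2+\abs\beta\leq C\norm{\dbar_bg-R\beta}_1 .
\]
\end{lem}

\begin{proof}
By Theorem~\ref{t-FS}, $\norm g_2\leq C\|\dbar_b^{\,*}\dbar_bg\|_0\leq C\|\dbar_bg\|_1$ on $N$. So $\dbar_bN$ is closed in $S^1$. Since $\mathbf H^2$ has finite dimension, the operator $(g,\beta)\mapsto\dbar_bg-R\beta$ has closed range. It remains to see that it is injective.

Suppose that $\dbar_bg=R\beta$. Then $\Box_bg=\dbar_b^{\,*}R\beta$ is smooth, so $g$ is smooth, and the class of $R\beta$ in $H^2_b(X,E)$ is zero. By Proposition~\ref{p-coh}, the harmonic form $\beta$ is exact. Hence $\beta=0$, and then $g=0$.
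\end{proof}

\begin{prop}\label{p-flat}
For $J$ close enough to $J_0$, we have $F=0$ and $Ds=0$.
\end{prop}

\begin{proof}
By \eqref{e-D2}, $Df=r_J(F)s$. Therefore
\[
\dbar_bf-RF_h=(\dbar_b-D)f+r_J(F-F_h)s+\big(r_J(F_h)s-r(F_h)z\big).
\]
We estimate the right side in $S^1$. The first term is $o(1)\norm f_2$, by \eqref{e-small} and because $\tau_J\to0$. The second is $o(1)\abs{F_h}$, by \eqref{e-F}. The third is $o(1)\abs{F_h}$, since $r_J\to r$ and $s\to z$ in $C^1$. Lemma~\ref{l-est} now gives
\[
\norm f_2+\abs{F_h}\leq o(1)\big(\norm f_2+\abs{F_h}\big).
\]
Thus $f=0$ and $F_h=0$. By \eqref{e-F}, $F=0$.
\end{proof}

No estimate for $\Box_b$ in degree two has been used. This is why the cases $p=2$ and $q=2$ are included.

\begin{proof}[Proof of Theorem~\ref{t-exist}]
By Proposition~\ref{p-flat}, $D$ makes $E$ a CR vector bundle over $(X,J)$, and $Ds=0$. Theorem~\ref{t-FS}, applied to this bundle, shows that $s$ is smooth.

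Since $A$ is flat, there is a unique $g:\tC\to\GL(V)$ such that $dg=gA$ and $g=I$ at a fixed base point. It satisfies $g(\gamma x)=\rho_J(\gamma)g(x)$, where the representation $\rho_J$ depends continuously on $\tau_J$, and hence on $J$.

Put $\Lambda=\iota_\cE A$. Contracting $dA+A\wedge A=0$ with $\cE$ gives $d\Lambda=\Lambda A-A\Lambda$. So $g\Lambda g^{-1}$ is a constant matrix $\Lambda_0$. Thus $\cE g=\Lambda_0g$ and $\bE g=0$, that is, $g(t\cdot x)=e^{t\Lambda_0}g(x)$.

The map $\Psi_J=gs$ therefore satisfies \eqref{e-dev}, with $B=I+\Lambda_0$. As $J\to J_0$, we have $B\to I$, $\rho_J(\gamma)\to I$ for each $\gamma$, and $\Psi_J\to z$ in $C^3$ on compact sets. So $\Psi_J$ is an immersion near $K$, hence everywhere, and it is $\varepsilon_0$-small.

The differential $d\Psi_J=g(ds+As)$ vanishes on $\bE$. It vanishes on the lifts $\hat Z$ because $Ds=0$. Comparing ranks, we see that $\hat T_J$ is the CR structure pulled back by $\Psi_J$. Hence $\Psi_J$ induces $J$.

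It remains to prove unimodularity. By \eqref{e-frame}, $\Psi_J^*dz=\eta\,d\Omega_J$ for a nowhere vanishing function $\eta$ on $\tC$. This function is CR because both forms are closed. It satisfies
\[
\eta(\gamma x)=\det\rho_J(\gamma)\,\eta(x),\qquad \eta(t\cdot x)=e^{t(\tr B-n-1)}\eta(x).
\]
Apply Theorem~\ref{t-cont} to $(\eta,1/\eta)$. We get an entire function on $V$, without zeros, which obeys the same transformation rules. Evaluating them at the origin gives $\det\rho_J=1$ and $\tr B=n+1$.
\end{proof}

\section{The proof of Theorem~\ref{main}}\label{s-proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\rho_J$ be the holonomy given by Theorem~\ref{t-exist}. Part (b) is Proposition~\ref{p-field}.

For (a), only positivity remains to be checked. Let $\nabla_0$ be the restriction to $X$ of the Fubini--Study connection on $K_{J_0}^{-1}=\mathcal O(n+1)|_X$. Identify $K_J$ with $K_{J_0}$ by orthogonal projection. Along $T^{0,1}_J$, the partial connection of $K_J^{-1}$ equals $\nabla_0+b$, where $b\to0$ in $C^\infty$. Extend $b$ to a one-form which vanishes on $T^{1,0}_J$ and on a fixed real vector field transversal to $H$. Then $\nabla_0+b-\overline b$ is a metric connection extending the partial connection. Its curvature tends to that of $\nabla_0$. So it is positive on $T^{1,0}_J$ if $\cN$ is small.

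We prove (c). Let $\rho:\Gamma\to\SL(V)$ be close to the trivial representation, and define $B$ by \eqref{e-B}. The matrix $B-I$ has trace zero, and it commutes with $\rho$ because $c$ is central. The map $\tC\to X$ is a principal bundle for the group
\[
\hat\Gamma=(\Gamma\times\C)/\langle(c^{-1},2\pi i)\rangle,
\]
and $\hat\rho(\gamma,t)=\rho(\gamma)e^{t(B-I)}$ is a representation of $\hat\Gamma$.

Fix local sections $\sigma_l$ of this bundle over a finite open cover of $X$, and a subordinate partition of unity $\psi_l$. Over the $l$-th open set write $x=h_l(x)\sigma_l$, with $h_l(x)\in\hat\Gamma$. Put
\[
\Psi_\rho(x)=\sum_l\psi_l\,\hat\rho(h_l(x))\,z(x).
\]
This map satisfies \eqref{e-dev}. As $\rho$ tends to the trivial representation, $\Psi_\rho\to z$ in $C^\infty$ on compact sets. So $\Psi_\rho$ is an $\varepsilon_0$-small unimodular developing map, and the structure $J(\rho)$ which it induces tends to $J_0$. By Proposition~\ref{p-unique}, $\rho$ is conjugate to $\rho_{J(\rho)}$.
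\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(i) Let $G$ be the Zariski closure of $G(\rho_J)$. It has the same rational invariants as $G(\rho_J)$. Suppose that there are $n$ algebraically independent invariants, and let $M$ belong to the Lie algebra of $G$. The vector fields $Mz$ and $Bz$ annihilate these invariants, so they are proportional at every point. Hence $B^{-1}M$ is scalar, and the Lie algebra of $G$ is $\C B$. Since $\tr B\neq0$, the group $G\cap\SL(V)$ is finite. It contains $\rho_J(\Gamma)$.

Conversely, suppose that $\rho_J(\Gamma)$ is finite. Then $e^{2\pi ilB}=I$ for some integer $l\geq1$, so the matrices $e^{tB}$ form a one-dimensional algebraic torus, of finite index in $G$. By Rosenlicht's theorem, the field of invariants has transcendence degree $n$.

(ii) Let $\mathcal O_1$ be the set of representations for which some $\rho(\gamma)$ has an eigenvalue off the unit circle. It is open and invariant under conjugation. Since $\Gamma$ maps onto $\mathbb Z$, its closure contains the trivial representation. By Theorem~\ref{main}, the set $\{J\in\cN;\ \rho_J\in\mathcal O_1\}$ is open and has $J_0$ in its closure.

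A CR immersion of $(X,J)$ into a projective space extends locally to a holomorphic map on an $n$-dimensional manifold. The kernel of its differential is a complex subspace which meets a real hyperplane only in zero, so it is zero. Thus $\mathcal M(X,J)$ has transcendence degree $n$. By (i), this is impossible if $\rho_J\in\mathcal O_1$.

(iii) Let $\mathcal O_2\subset\mathcal O_1$ consist of the representations whose adjoint action on $\mathfrak{sl}(V)$ is irreducible. This set is invariant under conjugation, and it is open by compactness of the Grassmannians. If $\rho\in\mathcal O_2$, the Lie algebra of the Zariski closure of $\rho(\Gamma)$ is non-zero and invariant under the adjoint action. So this closure is $\SL(V)$, which is transitive on $V\setminus0$ and has only constant invariants. By Theorem~\ref{main}, it suffices to show that the closure of $\mathcal O_2$ contains the trivial representation.

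Let $g_1=\operatorname{diag}(e^{t_0},\dots,e^{t_n})$, where $t_1,\dots,t_n$ are real numbers, linearly independent over $\mathbb Q$, and $t_0=-t_1-\dots-t_n$. Let $g_2=I+M$, where $M$ is a nilpotent matrix of rank one with no zero entry. Both can be taken arbitrarily close to $I$. The Lie algebra of the Zariski closure of $\langle g_1,g_2\rangle$ contains $M$ and all traceless diagonal matrices. It therefore contains each root component of $M$, and equals $\mathfrak{sl}(V)$. Sending the two free generators to $g_1$ and $g_2$ gives a representation in $\mathcal O_2$.
\end{proof}

\section{Examples}\label{s-ex}

\subsection{Tubes around projective manifolds}

\begin{lem}\label{l-tube}
Let $Y\subset\PP^n$ be a connected projective submanifold of dimension $q$ and codimension $p+1\geq3$. For small $\epsilon>0$, the set $X$ of points at Fubini--Study distance $\epsilon$ from $Y$ is a connected hypersurface with non-degenerate Levi form of signature $(p,q)$, and $\pi_1(X)=\pi_1(Y)$.
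\end{lem}

\begin{proof}
The manifold $X$ is an $S^{2p+1}$-bundle over $Y$. This gives the topological statements.

The normal bundle of $Y$ is a quotient of $T\PP^n|_Y$, so its quotient metric $h$ has Griffiths positive curvature $R^h$. Take local holomorphic coordinates $(y,w)$ with $Y=\{w=0\}$. The squared distance to $Y$ is $\varrho=\abs w_h^2+O(\abs w^3)$. Hence $\epsilon^{-2}\varrho(y,\epsilon w)\to\abs w_h^2$ in $C^\infty$ on compact sets. By compactness of $Y$, it suffices to compute the Levi form of the unit sphere bundle of the normal bundle.

In a holomorphic frame which is normal at the point considered, the complex Hessian of $\abs w_h^2$ is $\abs{dw}^2-\langle R^hw,w\rangle$, and the complex tangent space is $T_yY\oplus w^\perp$. The Levi form is thus negative on the first summand, of dimension $q$, and positive on the second, of dimension $p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-open}]
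Changing the sign of the Levi form if necessary, assume $q\leq p$, and put $n=p+q+1$. Let $Y$ be the product of a curve of genus two with $\PP^{q-1}$. Since $n\geq2q+1$, it embeds in $\PP^n$. Let $X$ be given by Lemma~\ref{l-tube}.

The group $\Gamma$ maps onto $\pi_1(X)$. This is a surface group of genus two, so it maps onto a free group of rank two. Let $\cU\subset\cN$ be the open set given by Corollary~\ref{cor}(iii). By Theorem~\ref{main}, every $J\in\cU$ satisfies (i) and (iii), and $K_J^{-1}$ is positive.

Finally, the form $\Psi_J^*(\iota_{Bz}dz)$ identifies CR sections of $K_J^{-k}$ with CR functions on $\cC$ which are homogeneous of degree $k(n+1)$. By Theorem~\ref{t-cont}, such a function comes from an entire function on $V$ which is invariant under $\rho_J(\Gamma)$. Each term of its Taylor series is then invariant under $\SL(V)$. So the function is constant, and it is zero if $k\geq1$.
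\end{proof}

\subsection{Tubes around abelian varieties}

In the preceding example $X$ contains a $2$-sphere of non-zero degree in $\PP^n$. So $c$ has finite order, $B=I$ for small holonomy, and the nearby structures are locally modelled on $\PP^n$. In general the linear flow in Theorem~\ref{main} is needed.

Let $Y\subset\PP^n$ be an abelian variety of dimension $q\geq2$, with $n\geq2q+1$, and let $X$ be as in Lemma~\ref{l-tube}. Then $\Gamma$ is the central extension of $\mathbb Z^{2q}$ by $\langle c\rangle\cong\mathbb Z$ defined by the polarization. It is a lattice in a Heisenberg group, and so has a faithful representation by unipotent upper triangular matrices of size $q+2\leq n+1$.

Conjugation by diagonal matrices brings this representation arbitrarily close to the trivial one. By \eqref{e-B}, the matrix $B-I$ is then non-zero and nilpotent. The corresponding CR structures $J(\rho)$ tend to $J_0$, and Corollary~\ref{cor}(i) shows that none of them embeds in a projective space.

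\end{document}
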